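\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\covgon}{cov.gon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
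\DeclareMathOperator{\Prym}{Prym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\title[Covering gonality of abelian fourfolds and fivefolds]{The tetragonal construction and the covering gonality of abelian fourfolds and fivefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The tetragonal construction is governed by linear algebra in a single fibre of a cover of the line. We use it to show that a general abelian fourfold contains a curve of gonality four. We then prove that on a very general abelian variety of dimension $g$, every rational equivalence class of effective zero-cycles of degree less than $g$ is countable, and that the same holds in degree $g$ once $g\geq 5$. It follows that the covering gonality of a very general abelian variety is $4$ in dimension four and $6$ in dimension five.
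\end{abstract}

\maketitle

\section{Introduction}

The covering gonality $\covgon(X)$ of a projective variety is the least gonality of a family of curves covering $X$. It measures how far $X$ is from being uniruled; see \cite{BDELU} and the survey \cite{CM}. An abelian variety is covered by the translates of any curve on it, so in this case one asks for the least gonality of a single curve.

The known lower bounds come from zero-cycles. An \emph{orbit of degree $k$} on an abelian variety $A$ is a fibre of the map $\Sym^kA\to\CH_0(A)$, and a $k$-gonal curve on $A$ produces an orbit of positive dimension. Following \cite{Martin}, let $\mathscr G(k)$ be the least $g$ such that a very general abelian variety of dimension $g$ has no such orbit. Pirola \cite{Pirola} proved $\mathscr G(2)\leq 3$, and Alzati and Pirola \cite{AP} proved $\mathscr G(3)\leq4$. Voisin \cite{Voisin} showed that $\mathscr G(k)$ is always finite, and conjectured a linear bound for the gonality. Martin \cite{Martin} confirmed her conjecture by proving $\mathscr G(k)\leq 2k-2$ for $k\geq3$. He obtained the stronger bound $k+1$ for the single orbit of $k\{0\}$.

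These results determine the covering gonality of a very general abelian variety up to dimension three, where it takes the values $2,2,3$. In dimensions four and five they give the lower bound $4$. Upper bounds come from Prym varieties. A general abelian fourfold contains curves of genus seven \cite{BCV}, whose gonality is at most $5$. A general principally polarised abelian fivefold contains Abel--Prym curves of genus eleven, whose gonality is $6$ \cite{AF}. To our knowledge the exact value was open in both dimensions.

Our starting point is Donagi's tetragonal construction \cite{Donagi}, in the form given to it by R\"ohrle and Saillez \cite{RS} in their proof of the tropical Donagi theorem. They treat a double cover of a four-sheeted cover of a tree one fibre at a time, using correspondences from \cite{IL}. Over a simply connected base the sixteen sections of a fibre split into two new towers. An identity in one fibre relates the Prym varieties, and the polarisation is evaluated as a sum of fibrewise terms over the base. They also allow the curves in a tower to be disconnected. We apply the construction to a tower over $\PP^1$ in which one of the four sheets is a rational curve, and we evaluate the polarisation fibrewise for an arbitrary family of zero-cycles. Our main theorem is the following.

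\begin{theorem}\label{thm:main}
Let $A$ be a very general complex abelian variety of dimension $g$ with a polarisation of any fixed type. Then
\[
\covgon(A)=4\quad\text{if } g=4,\qquad\qquad \covgon(A)=6\quad\text{if } g=5.
\]
\end{theorem}

The lower bounds hold for rational equivalence, and in every dimension.

\begin{theorem}\label{thm:orbits}
Let $A$ be a very general complex abelian variety of dimension $g\geq3$ with a polarisation of any fixed type.
\begin{enumerate}
\item Every orbit of degree $k<g$ on $A$ is countable.
\item If $g\geq5$, then every orbit of degree $g$ on $A$ is countable.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:G}
For all $k\geq2$ we have $\mathscr G(k)\leq k+1$, with equality exactly for $k=2,3,4$. Moreover $\mathscr G(5)=5$ and $\mathscr G(6)=6$.
\end{corollary}

Section~\ref{sec:tetragonal} proves the upper bounds. The curve that we obtain in dimension four already occurs in the ramified trigonal construction of Lange and Ortega \cite{LO2}, together with its map of degree four. Its consequence for the covering gonality seems not to have been noticed.

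Section~\ref{sec:lower} proves Theorem~\ref{thm:orbits}. Here the tetragonal construction itself is not used, only the fibrewise point of view. The proofs in \cite{Pirola,AP,Voisin,Martin} specialise to non-simple abelian varieties, whereas we stay at a general point of the moduli space. Mumford's theorem on holomorphic forms \cite{Mumford69} gives identities for the first derivatives of a moving zero-cycle. From these we build an endomorphism of the tangent space of the moduli space. The positivity of the polarisation forbids this endomorphism to have a large eigenspace, while for cycles of small degree the identities force it to have one.

Section~\ref{sec:examples} contains two examples. Finally, in Section~\ref{sec:beyond} we explain what remains undetermined beyond dimension five.

\section{Preliminaries}

\subsection{Gonality and orbits}\label{sec:gon}

We work over $\C$. Curves are smooth and projective, and they are connected unless stated otherwise. Gonality does not increase when one passes to the image of a curve under a non-constant map. Hence, for an abelian variety $A$, the number $\covgon(A)$ is the least gonality of a curve admitting a non-constant morphism to $A$.

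Chow groups have rational coefficients. An orbit is a countable union of closed subsets of $\Sym^kA$ \cite{Mumford69,Roitman}, so it is either countable or contains a curve. If $C\to A$ is non-constant and $C\to\PP^1$ has degree $k$, then the images of the fibres form a curve in an orbit of degree $k$. Adding a fixed point of $A$ gives such a curve in every higher degree.

Curves and orbits can be pushed forward along isogenies, so both questions depend only on the isogeny class of $A$. A very general abelian variety with a polarisation of a given type is isogenous to a very general principally polarised one. We therefore consider only principal polarisations.

\subsection{Period matrices}

Let $V=\C^g$ be the space of column vectors, and let $T$ be the space of symmetric $g\times g$ matrices. For $y\in V$ put $y^2=yy^\tp\in T$. For a subspace $X\subseteq V$, let $S^2X\subseteq T$ be the span of the $y^2$ with $y\in X$. Note that
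\begin{equation}\label{eq:S2X}
v\gamma\in X\qquad\text{for all } v\in S^2X \text{ and } \gamma\in\C^g.
\end{equation}
The Siegel upper half space is open in $T$, and its point $\tau$ corresponds to $A_\tau=V/(\Z^g+\tau\Z^g)$. We write $z$ for the coordinate on $V$. If $z=p+\tau q$ with $p,q$ real, then the class of the polarisation $\Theta$ is $\pm\sum_a dp_a\wedge dq_a$.

\subsection{Pryms}\label{sec:pryms}

Let $\wt Y\to Y$ be a connected double cover with involution $\iota$, either \'etale or branched at two points. The Prym variety $\Prym(\wt Y/Y)$ is generated by the divisor classes $[x-\iota x]$ with $x\in\wt Y$. It is principally polarised, of dimension $g(Y)-1$ in the first case and $g(Y)$ in the second \cite{Mumford74}. We use two known facts.

\begin{enumerate}
\item[(P1)] A general principally polarised abelian fivefold is the Prym variety of an \'etale double cover of a curve of genus six (Wirtinger; see \cite{DS}).
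\item[(P2)] Let the cover be given by $\eta\in\Pic^1(Y)$ with $\eta^{2}\cong\mathcal O_Y(b_1+b_2)$. The codifferential of the Prym map at this cover is the multiplication map $\Sym^2H^0(K_Y\otimes\eta)\to H^0(K_Y^2\otimes\eta^2)$; see \cite{LO1}.
\end{enumerate}

\section{The tetragonal construction}\label{sec:tetragonal}

\subsection{Towers and orientability}

A \emph{tower} is a sequence $\wt\Gamma\to\Gamma\to\PP^1$ of finite maps of degrees $2$ and $4$ between possibly disconnected curves. We write $\iota$ for the involution of $\wt\Gamma$. Over a point which is not a branch value of $\wt\Gamma\to\PP^1$, we label the fibre by $x_1^\pm,\dots,x_4^\pm$, with $\iota x_j^+=x_j^-$. The sixteen divisors
\[
x^{\epsilon_1\epsilon_2\epsilon_3\epsilon_4}=x_1^{\epsilon_1}+x_2^{\epsilon_2}+x_3^{\epsilon_3}+x_4^{\epsilon_4}
\]
form an unramified cover of the complement of the branch values. They fall into two classes of eight, according to the parity of the number of minus signs.

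\begin{definition}
A tower is \emph{orientable} if the monodromy preserves each of the two classes. In this case we write $\wt\Lambda\to\PP^1$ for the smooth completion of one of the two resulting covers of degree eight.
\end{definition}

A signed permutation preserves the two classes if and only if it is an even permutation of the eight points $x_j^\pm$. Since $\PP^1$ is simply connected, the monodromy group is generated by the local monodromies. A tower is therefore orientable as soon as all its local monodromies are even. The next lemma is the fibrewise identity used in \cite[Section~2]{IL} and \cite[Section~4]{RS}.

\begin{lemma}\label{lem:fibre}
Let $x$ be a general point of any component of $\wt\Gamma$ in an orientable tower. Exactly four points $\zeta\in\wt\Lambda$ contain $x$, and as divisors on $\wt\Gamma$ they satisfy
\[
\sum_{\zeta\ni x}(\zeta-\iota\zeta)=4(x-\iota x).
\]
\end{lemma}

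\begin{proof}
Label the fibre so that $x=x_1^+$ and $x^{++++}\in\wt\Lambda$. The four points are $x^{++++}$, $x^{++--}$, $x^{+-+-}$ and $x^{+--+}$. For $j\neq1$, each of $x_j^+$ and $x_j^-$ occurs in two of them, so these terms cancel.
\end{proof}

\subsection{A tower with a rational sheet}

Let $h:Y\to\PP^1$ have degree three, and let $\wt Y\to Y$ be a double cover branched at two points $b_1,b_2$. We call this data \emph{good} if $g(Y)\geq 1$ and the points $h(b_1)$, $h(b_2)$ are distinct and are not branch values of $h$. In that case let $O\to\PP^1$ be the double cover branched at $h(b_1)$ and $h(b_2)$. The curve $O$ is rational.

\begin{proposition}\label{prop:tetragonal}
For good data, $\covgon\big(\Prym(\wt Y/Y)\big)\leq4$.
\end{proposition}

\begin{proof}
Consider the tower
\[
\wt Y\sqcup O\longrightarrow Y\sqcup\PP^1\longrightarrow\PP^1 .
\]
Over a branch value of $h$ the double cover is unramified, so the cycles of the local monodromy occur in pairs of equal length. Over $h(b_i)$ the local monodromy consists of one transposition on $\wt Y$ and one on $O$. All local monodromies are even, and hence the tower is orientable.

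A general point of $\wt\Lambda$ has the form $\zeta=\zeta_Y+\zeta_O$, where $\zeta_Y$ is a divisor of degree three on $\wt Y$ and $\zeta_O$ is a point of $O$. We obtain morphisms
\[
\wt\Lambda\longrightarrow O,\quad \zeta\mapsto\zeta_O,
\qquad\qquad
f:\wt\Lambda\longrightarrow\Prym(\wt Y/Y),\quad\zeta\mapsto[\zeta_Y-\iota\zeta_Y].
\]
The first is finite of degree four by Lemma~\ref{lem:fibre}. Since $O$ is rational, every component of $\wt\Lambda$ has gonality at most four. By the same lemma, $\sum_{\zeta\ni x}f(\zeta)=4[x-\iota x]$ for general $x\in\wt Y$. The right hand side is not constant in $x$, so $f$ is non-constant on some component of $\wt\Lambda$.
\end{proof}

The Prym map for covers of genus four curves with two branch points is known to be dominant; see \cite{FNS}. We include the short verification.

\begin{lemma}\label{lem:dominant}
A general principally polarised abelian fourfold is the Prym variety of good data with $g(Y)=4$.
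\end{lemma}

\begin{proof}
Let $Y$ be a non-hyperelliptic curve of genus four. It has one or two pencils of degree three, which we write as $M$ and $K_Y-M$ in additive notation. Let $W_2\subset\Pic^2(Y)$ be the surface of effective classes, and let $\Sigma=\{\eta\in\Pic^1(Y): 2\eta\in W_2\}$.

Suppose that the map in (P2) is not injective for some $\eta\in\Sigma$. Then $|K_Y+\eta|$ maps $Y$ into a quadric of rank three or four in $\PP^3$. Its rulings give $K_Y+\eta=M_1+M_2$ with $h^0(M_i)\geq2$. The total degree is seven, so we may assume that $M_1$ has degree three and $M_2$ has degree four. By Riemann--Roch, $K_Y-M_2=M_1-\eta$ is effective. Thus $\eta$ lies on one of the surfaces $M-W_2$ and $K_Y-M-W_2$.

The surface $\Sigma$ is invariant under all $2$-torsion translations. If it were contained in the union of these two irreducible surfaces, then some non-zero translation would preserve $W_2$. This translation would also preserve the theta divisor $W_3=W_2+W_1$, which is impossible. So the map in (P2) is injective at a general point $\eta$ of some component of $\Sigma$. For such $\eta$ the class $2\eta=b_1+b_2$ is general in $W_2$, and the data are good. The Prym map is therefore submersive at some good cover, and the claim follows.
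\end{proof}

\subsection{The upper bounds}

\begin{proposition}\label{prop:upper}
A general principally polarised abelian variety has covering gonality at most $4$ in dimension four, and at most $6$ in dimension five.
\end{proposition}

\begin{proof}
The first statement follows from Proposition~\ref{prop:tetragonal} and Lemma~\ref{lem:dominant}.

The second is known \cite{AF}, and we recall the argument. By (P1) we may consider $\Prym(\wt Y/Y)$, where $Y$ has genus six and the cover is given by a non-trivial $2$-torsion class $\eta$. By Poincar\'e's formula the threefolds $W_3$ and $W_3+\eta$ in $\Pic^3(Y)$ have positive intersection number. Hence $\eta=E_1-E_2$ with $E_1,E_2$ effective of degree three. The function field of $\wt Y$ is obtained by adjoining the square root of a function with divisor $2E_1-2E_2$. This square root is a non-constant function of degree at most six on $\wt Y$, and $x\mapsto[x-\iota x]$ is a non-constant map from $\wt Y$ to the Prym variety.
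\end{proof}

\section{The lower bound}\label{sec:lower}

Fix $g\geq3$ and $k\geq1$. Throughout this section we assume that the principally polarised abelian varieties of dimension $g$ with an uncountable orbit of degree $k$ are not contained in a countable union of proper closed subvarieties of the moduli space. Our goal is to prove that $k\geq g$, and that $k>g$ if $g\geq5$.

Hilbert schemes have countably many components, so the curves in these orbits can be spread out. This yields the following data:
\begin{itemize}
\item a smooth variety $B$, \'etale over a fine moduli space with level structure, and the universal family $\cA\to B$;
\item smooth projective families of curves $\cC\to B$ and $\cD\to B$, where the fibres of $\cD$ are connected and those of $\cC$ may be disconnected;
\item a finite flat $B$-morphism $\pi:\cC\to\cD$ of degree $k$, and a $B$-morphism $f:\cC\to\cA$.
\end{itemize}
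For each $b\in B$, the map $f$ is non-constant on some component of $\cC_b$, and the cycles $Z_t=f_*\pi^*(t)$ with $t\in\cD_b$ all have the same class in $\CH_0(\cA_b)$. Multiple points of the cycles are accounted for by repeating components of $\cC$.

Locally we identify $B$ with an open subset of the Siegel space, so that its tangent space is $T$. Then $f$ is locally given by a $V$-valued function $z$ on $\cC$, which is well defined up to
\begin{equation}\label{eq:branch}
z\longmapsto z+n+\tau\gamma,\qquad n,\gamma\in\Z^g.
\end{equation}
Let $t\in\cD_b$ be a point over which $\pi$ is unramified, and denote a local coordinate of $\cD_b$ by $t$ as well. For $x\in\pi^{-1}(t)$ choose a branch of $z$ and a linear lifting $v\mapsto\wt v$ of $T$ to the tangent space of $\cC$ at $x$. Put
\[
u_x=\frac{\partial z}{\partial t}(x)\in V,\qquad\qquad \phi_x:T\to V,\quad \phi_x(v)=dz(\wt v).
\]
A different lifting changes $\phi_x(v)$ by a multiple of $u_x$. A different branch changes it by $v\gamma$.

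\subsection{Identities in a fibre}

The following lemma is Mumford's argument \cite{Mumford69}, applied over a linear slice of the Siegel space. Its summands are values of adjoint forms in the spirit of Collino and Pirola \cite{CP}.

\begin{lemma}\label{lem:mumford}
Let $b\in B$ be general. For all but finitely many $t\in\cD_b$ the following holds. For every subspace $X\subseteq V$, every $j\geq0$ and all $v_1,\dots,v_j\in S^2X$,
\begin{equation}\label{eq:moments}
\sum_{x\in\pi^{-1}(t)}u_x\wedge\phi_x(v_1)\wedge\dots\wedge\phi_x(v_j)=0\qquad\text{in }\textstyle\bigwedge^{j+1}(V/X).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:S2X} the summands do not depend on the choices above. After an \'etale base change we may assume that $\cD\to B$ has a section. Write $Z^0_t$ for the cycle attached to the value of this section in the fibre containing $t$. It depends only on the image of $t$ in $B$.

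Spreading out the rational equivalences, we find an integer $m>0$, a dominant \'etale map $S\to\cD$, a smooth projective family of possibly disconnected curves $\cE\to S$, a $B$-morphism $e:\cE\to\cA$ and a finite $S$-morphism $h:\cE\to\PP^1\times S$ such that
\begin{equation}\label{eq:rat}
e_*\big(h^*(0,s)-h^*(\infty,s)\big)=m\,(Z_s-Z_s^0)\qquad\text{for all } s\in S.
\end{equation}
After shrinking $S$, we may assume that each cycle in \eqref{eq:rat} is locally a sum of holomorphic sections. We may also assume that $h$ has the local form $(\xi,s)\mapsto(\xi^r,s)$ over $0$ and $\infty$. For general $b$, the image of $S$ contains all but finitely many points of $\cD_b$. Let $t$ be a point of this image over which $\pi$ is unramified, and let $\tau_0$ be a period matrix at $b$.

Restrict all families to a small neighbourhood $B_X$ of $\tau_0$ in the affine space $\tau_0+S^2X$, and indicate this by a subscript $X$. The restricted spaces are manifolds, because their maps to $B$ are submersions. On $B_X$ the form $d\tau\,\gamma$ takes values in $X$, by \eqref{eq:S2X}. So \eqref{eq:branch} shows that $\alpha(dz)$ is a global holomorphic $1$-form on $\cA_X$ for each linear form $\alpha$ vanishing on $X$. Let $\Omega$ be a wedge product of $j+1$ such forms. For a local sum of sections $Z=\sum\sigma_\nu$ write $Z^*\Omega=\sum\sigma_\nu^*\Omega$.

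The trace of $e^*\Omega$ under $h$ is a holomorphic form on $\PP^1\times S_X$, and so it is pulled back from $S_X$. Its restrictions to $\{0\}\times S_X$ and $\{\infty\}\times S_X$ therefore agree. By the local form of $h$, these restrictions are the forms attached to the two cycles on the left of \eqref{eq:rat}. Hence $Z^*\Omega=(Z^0)^*\Omega$.

The form $(Z^0)^*\Omega$ is pulled back from $B_X$, so its contraction with $\partial/\partial t$ is zero. Evaluating $Z^*\Omega$ on $\partial/\partial t$ and on lifts of $v_1,\dots,v_j$, for all choices of $\Omega$, gives \eqref{eq:moments}.
\end{proof}

\subsection{The polarisation as an obstruction}

From now on we fix a general $b$ and write $C=\cC_b$ and $D=\cD_b$. The restriction $\omega$ of $dz$ to $C$ is a well-defined $V$-valued holomorphic $1$-form.

Cover $D$ by finitely many small coordinate discs $\Delta_i$. Near $\pi^{-1}(\Delta_i)$ choose a branch $z_i$ of $z$, and along $\pi^{-1}(\Delta_i)$ choose a holomorphic lifting of $T$ to the tangent bundle of $\cC$. This defines a holomorphic function $\phi_i:\pi^{-1}(\Delta_i)\to\Hom(T,V)$, also at the ramification points of $\pi$. Set
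\[
\Psi_i(v)=\Tr_\pi\big(\omega\,\phi_i(v)^\tp\big),\qquad v\in T.
\]
This is a $g\times g$ matrix of holomorphic $1$-forms on $\Delta_i$. At a point $t$ which is not a branch value, it equals $\sum_xu_x\phi_x(v)^\tp\,dt$. For such $t$ we define
\[
R_t=\operatorname{span}\{u_x^2: x\in\pi^{-1}(t)\}\subseteq T,\qquad \dim R_t\leq k.
\]

On overlaps we have $z_i-z_j=n_{ij}+\tau\gamma_{ij}$ with $n_{ij},\gamma_{ij}$ locally constant. The dependence of $\phi_x$ on the choices gives
\begin{equation}\label{eq:cocycle}
\Psi_i(v)-\Psi_j(v)\equiv N_{ij}\,v \pmod{R_t\,dt},\qquad\text{where } N_{ij}=\Tr_\pi\big(\omega\,\gamma_{ij}^\tp\big).
\end{equation}
Let $\lambda_{ij}=\frac1g\tr N_{ij}$, where $\tr$ is the trace of a matrix. This is a cocycle of holomorphic $1$-forms on $D$, built from sums over the fibres of $\pi$. It computes the degree of $C$ with respect to the polarisation.

\begin{lemma}\label{lem:class}
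The class of $(\lambda_{ij})$ in $H^1(D,K_D)$ is non-zero.
\end{lemma}

\begin{proof}
The class of $(g\lambda_{ij})$ is the image of the class of $(\gamma_{ij}^\tp\omega)$ under the trace map $H^1(C,K_C)\to H^1(D,K_D)$, and this map is compatible with integration. On $C$ write $z_i=p_i+\tau q_i$ with $p_i,q_i$ real. Then $\gamma_{ij}=q_i-q_j$, so up to sign a Dolbeault representative of $(\gamma_{ij}^\tp\omega)$ is
\[
\sum_a dq_a\wedge\omega_a=\sum_a dq_a\wedge dp_a .
\]
Here we used that $\tau$ is symmetric. The integral of this form over $C$ is $\pm\deg f^*\Theta$, which is non-zero.
\end{proof}

\begin{lemma}\label{lem:F}
There is a unique traceless matrix $N_i$ of holomorphic $1$-forms on $\Delta_i$ such that
\[
F_i(v)=\Psi_i(v)-N_i\,v
\]
is symmetric for every $v\in T$. On overlaps, $F_i(v)-F_j(v)\equiv\lambda_{ij}\,v$ modulo $R_t\,dt$.
\end{lemma}

\begin{proof}
Fix $t$ as in Lemma~\ref{lem:mumford}. The alternating part of $\Psi_i(y^2)/dt$ is $\beta(y)=\sum_xu_x\wedge\phi_x(y^2)$, which is a quadratic function of $y\in V$ with values in $\bigwedge^2V$. Equation \eqref{eq:moments} for $X=\C y$ and $j=1$ says that $y\wedge\beta(y)=0$.

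The Koszul complex of multiplication by $y$ on $\C[y]\otimes\bigwedge^\bullet V$ is exact in degrees less than $g$, and $g\geq3$. Hence $\beta(y)=Ny\wedge y$ for a matrix $N$, which is unique up to adding a scalar. The alternating part of $Ny^2=(Ny)y^\tp$ is $Ny\wedge y$, and the $y^2$ span $T$. So the traceless choice of $N$ has the required property at $t$. It is obtained from $\Psi_i$ by a fixed linear map. It is therefore holomorphic on $\Delta_i$, and the symmetry holds everywhere by continuity.

By \eqref{eq:cocycle}, we have $F_i(v)-F_j(v)\equiv(N_{ij}-N_i+N_j)v$ modulo $R_t\,dt$. Thus $(N_{ij}-N_i+N_j)v$ is symmetric for all $v$, which forces $N_{ij}-N_i+N_j$ to be scalar. Taking the trace shows that this scalar is $\lambda_{ij}$.
\end{proof}

After dividing by $dt$, we regard $F_i(t)$ as an endomorphism of $T$. In the language of linear control theory, the next proposition says that the pair $(F_i(t),R_t)$ is controllable.

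\begin{proposition}\label{prop:control}
For all but finitely many $t$, no proper subspace of $T$ contains $R_t$ and is invariant under $F_i(t)$. In particular
\[
\im\big(F_i(t)-\lambda\big)+R_t=T\qquad\text{for every }\lambda\in\C.
\]
\end{proposition}

\begin{proof}
Let $E_t=R_t+F_i(t)R_t+F_i(t)^2R_t+\cdots$ be the smallest invariant subspace containing $R_t$. By Lemma~\ref{lem:F} it does not depend on $i$ or on the local coordinate.

Near any point $t_0\in D$, the vectors $u_x$ are meromorphic functions of a root of $t-t_0$, and $F_i$ is holomorphic. So outside a finite subset of $D$ the spaces $E_t$ form a holomorphic subbundle of the trivial bundle with fibre $T$. Since $D$ is connected, this subbundle has a well-defined corank $r$.

Suppose that $r>0$, and define
\[
\mu_i=\frac1r\,\tr\big(F_i(t)\text{ acting on }T/E_t\big)\,dt .
\]
This is a holomorphic $1$-form on the complement of a finite set in $\Delta_i$. Its coefficient is an average of eigenvalues of $F_i(t)$, and is therefore locally bounded on $\Delta_i$. Hence $\mu_i$ extends holomorphically to $\Delta_i$. Lemma~\ref{lem:F} gives $\mu_i-\mu_j=\lambda_{ij}$, which contradicts Lemma~\ref{lem:class}. So $r=0$.

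For the last statement, note that $\im(F_i(t)-\lambda)+R_t$ is invariant under $F_i(t)$ and contains $R_t$.
\end{proof}

\subsection{Cycles of small degree}

The rest of the proof takes place in one fibre. Fix $i$ and a general $t\in\Delta_i$, label the fibre by $x=1,\dots,k$, and drop $i$ and $t$ from the notation. We have vectors $u_x\in V$, linear maps $\phi_x:T\to V$, a matrix $N$, an endomorphism $F$ of $T$, and the span $R$ of the $u_x^2$. For all $y,y'\in V$, $v\in T$ and $\lambda\in\C$ they satisfy
\begin{gather}
\sum_xu_x=0,\label{eq:M0}\\
y\wedge\sum_xu_x\wedge\phi_x(y^2)=0,\label{eq:M1}\\
y\wedge y'\wedge\sum_xu_x\wedge\phi_x(y^2)\wedge\phi_x(y'^2)=0,\label{eq:M2}\\
F(v)=\sum_xu_x\phi_x(v)^\tp-Nv,\label{eq:F}\\
\im(F-\lambda)+R=T.\label{eq:control}
\end{gather}
The first three are \eqref{eq:moments} for $X=0$, $X=\C y$ and $X=\C y+\C y'$.

Let $U\subseteq V$ be the span of the $u_x$, and let $U^\perp$ be the space of vectors $w$ with $w^\tp U=0$. For $w\in U^\perp$ put $w^*=-N^\tp w$. Multiply \eqref{eq:F} on the left by $w^\tp$ and transpose. Since $F(v)$ and $v$ are symmetric, we get
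\begin{equation}\label{eq:wstar}
F(v)\,w=v\,w^*\qquad\text{for all } v\in T.
\end{equation}

\begin{lemma}\label{lem:noeigen}
If $w\in U^\perp$ is non-zero, then $w^*\notin\C w$.
\end{lemma}

\begin{proof}
Suppose that $w^*=\lambda w$. The non-zero linear form $v\mapsto w^\tp vw$ vanishes on $R$, and by \eqref{eq:wstar} it vanishes on $\im(F-\lambda)$. This contradicts \eqref{eq:control}.
\end{proof}

\begin{proposition}\label{prop:g}
We have $\dim U\geq g-1$, and hence $k\geq g$.
\end{proposition}

\begin{proof}
Suppose that $w_1,w_2\in U^\perp$ are linearly independent. As $F(v)$ is symmetric, \eqref{eq:wstar} gives $w_2^\tp v\,w_1^*=w_1^\tp v\,w_2^*$ for all $v\in T$. Taking $v=y^2$, we obtain the identity
\[
(w_2^\tp y)(w_1^{*\tp}y)=(w_1^\tp y)(w_2^{*\tp}y)
\]
of polynomials in $y$. Unique factorisation gives $w_1^*\in\C w_1$, contrary to Lemma~\ref{lem:noeigen}. So $\dim U\geq g-1$. Finally, $\dim U\leq k-1$ by \eqref{eq:M0}.
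\end{proof}

It remains to exclude the case $k=g\geq5$, which we now assume. Then $U$ is a hyperplane, and \eqref{eq:M0} is the only linear relation among the $u_x$. Let $w$ span $U^\perp$. By Lemma~\ref{lem:noeigen}, the subspace
\[
\Pi=\{y\in U: w^{*\tp}y=0\}
\]
has dimension $g-2\geq3$.

\begin{lemma}\label{lem:concurrent}
For general $y\in\Pi$ we have $F(y^2)\in R+\C y^2$.
\end{lemma}

\begin{proof}
For $y'\in U$ put $a_x(y')=w^\tp\phi_x(y'^2)$. We have $y'^2w=0$, so comparing \eqref{eq:F} with \eqref{eq:wstar} gives
\[
\sum_xa_x(y')\,u_x=(w^{*\tp}y')\,y'.
\]
Write $y'=\sum_xc_xu_x$. Since \eqref{eq:M0} is the only relation among the $u_x$, it follows that
\begin{equation}\label{eq:ax}
a_x(y')=(w^{*\tp}y')\,c_x+a,\qquad\text{with $a$ independent of $x$.}
\end{equation}

Now let $y\in\Pi$. By \eqref{eq:ax} the numbers $a_x(y)$ are all equal, so the vectors $\psi_x=\phi_x(y^2)-\phi_1(y^2)$ lie in $U$. We may replace $\phi_x(y^2)$ by $\psi_x$ in \eqref{eq:M1}, because of \eqref{eq:M0}. We may do the same in \eqref{eq:M2}, because of \eqref{eq:M1} for $y'$. Thus
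\[
y\wedge\sum_xu_x\wedge\psi_x=0\qquad\text{and}\qquad y\wedge y'\wedge\sum_xu_x\wedge\psi_x\wedge\phi_x(y'^2)=0 .
\]
Take $y'\in U$ and contract the second equation with $w$. All factors except the last lie in $U$, so
\[
\sum_xa_x(y')\;y\wedge y'\wedge u_x\wedge\psi_x=0 .
\]
Substitute \eqref{eq:ax}. The terms with $a$ sum to zero by the first equation, and we are left with
\[
(w^{*\tp}y')\sum_{x,x'}c_xc_{x'}\;y\wedge u_{x'}\wedge u_x\wedge\psi_x=0\qquad\text{for all } c\in\C^g .
\]
The first factor is a non-zero linear form in $c$, because $w^*\notin U^\perp$. Hence the sum vanishes identically. Its coefficient of $c_xc_{x'}$ gives
\begin{equation}\label{eq:meet}
y\wedge u_{x'}\wedge u_x\wedge(\psi_x-\psi_{x'})=0\qquad\text{for all } x\neq x'.
\end{equation}

Since $\dim\Pi\geq3$, a general $y\in\Pi$ lies in none of the planes $\C u_x+\C u_{x'}$. The affine lines $L_x=\psi_x+\C u_x$ in $U/\C y$ then have pairwise independent directions, and \eqref{eq:meet} says that any two of them meet. Their directions span a space of dimension $g-2\geq3$, so they do not lie in one plane. Lines which meet pairwise and are not coplanar pass through a common point. So there are $p\in V$ and $s_x,r_x\in\C$ with
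\[
\phi_x(y^2)=p+s_xu_x+r_xy\qquad\text{for all } x.
\]
By \eqref{eq:F} and \eqref{eq:M0},
\[
F(y^2)=\sum_xs_xu_x^2+\Big(\sum_xr_xu_x-Ny\Big)y^\tp .
\]
This matrix is symmetric, so the vector in brackets is a multiple of $y$.
\end{proof}

\begin{proposition}\label{prop:g+1}
The case $k=g\geq5$ does not occur.
\end{proposition}

\begin{proof}
We first determine the matrices of rank one in $R$. Suppose that exactly $m$ coefficients of $\sum_xs_xu_x^2$ are non-zero. Any $g-1$ of the $u_x$ are linearly independent. So the rank is $m$ if $m\leq g-1$, and it is at least $g-2\geq3$ if $m=g$. Hence $y^2\notin R$ unless $y$ is a multiple of some $u_x$.

By Lemma~\ref{lem:concurrent}, the classes of $F(y^2)$ and $y^2$ in $T/R$ are linearly dependent for general $y\in\Pi$, and therefore for all $y\in\Pi$. The congruence
\[
F(y^2)\equiv\lambda(y)\,y^2\pmod R
\]
thus defines a regular function $\lambda$ on the complement of a finite set in the projective space of lines in $\Pi$. This projective space has dimension $g-3\geq2$, so $\lambda$ is constant.

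It follows that $S^2\Pi$ lies in the kernel of the map $T\to T/R$ induced by $F-\lambda$. That map is surjective by \eqref{eq:control}, so its kernel has dimension $\dim R\leq g$. But $\dim S^2\Pi=\binom{g-1}{2}>g$ for $g\geq5$, which is a contradiction.
\end{proof}

We can now assemble the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:orbits}]
By Section~\ref{sec:gon} we may assume that the polarisation is principal. If either statement failed, then the standing assumption of this section would hold for some $k<g$, or for $k=g\geq5$. These cases are excluded by Propositions~\ref{prop:g} and~\ref{prop:g+1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A $k$-gonal curve gives an uncountable orbit of degree $k$. So Theorem~\ref{thm:orbits} yields $\covgon(A)\geq4$ for $g=4$ and $\covgon(A)\geq6$ for $g=5$. Proposition~\ref{prop:upper} gives the opposite inequalities.
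\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:G}]
Theorem~\ref{thm:orbits} gives $\mathscr G(k)\leq k+1$ for $k\geq2$, and $\mathscr G(k)\leq k$ for $k\geq5$. Conversely, very general abelian varieties of dimensions $1,2,3,4,5$ have uncountable orbits in all degrees at least $2,2,3,4,6$, respectively. In the first three cases this holds because they are isogenous to Jacobians, and in the last two it follows from Proposition~\ref{prop:upper}. Hence $\mathscr G(k)$ equals $3,4,5,5,6$ for $k=2,3,4,5,6$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
We describe the tetragonal curve on a very general abelian fourfold. Take good data with $g(Y)=4$, where $h$ has twelve simple branch values and the Prym variety is very general. By Theorem~\ref{thm:main}, a component of $\wt\Lambda$ on which $f$ is non-constant has degree four over $O$. So $\wt\Lambda$ is connected.

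The monodromy at $h(b_i)$ changes two signs, so it acts on the eight points of $\wt\Lambda$ as four transpositions. Hence $\wt\Lambda\to O$ is unramified over $h(b_i)$. Each branch value of $h$ has two preimages in $O$, and $\wt\Lambda\to O$ is simply branched over both. The Riemann--Hurwitz formula gives $2g(\wt\Lambda)-2=-8+24$, so $\wt\Lambda$ has genus nine.

Forgetting the point $\zeta_O$ identifies $\wt\Lambda$ with the curve of \cite{LO2}. It is shown there that $\iota$ acts freely on $\wt\Lambda$, and that the Prym variety of this involution is $\Prym(\wt Y/Y)$. So a very general principally polarised abelian fourfold has Abel--Prym curves of gonality four, although a general \'etale double cover of a genus five curve has gonality six \cite{AF}.
\end{example}

\begin{example}
For $k=g$, the identities \eqref{eq:moments} alone do not force $w^*\in\C w$. This is why Lemma~\ref{lem:concurrent} is needed. Let $e_1,\dots,e_g$ be the standard basis of $V$, set $e_{g+1}=e_1$, and fix $\gamma\in\C^g$. Define
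\[
u_x=e_x-e_{x+1},\qquad\phi_x(v)=\sum_{a\leq x}(v\gamma)_a\,e_a,\qquad x=1,\dots,g.
\]
These are the directions and positions of the legs of a tropical curve with a single cycle, whose edges have directions $e_1,\dots,e_g$.

The sum in \eqref{eq:moments} telescopes to $-e_1\wedge v_1\gamma\wedge\dots\wedge v_j\gamma$ for $j\geq1$, and this vanishes modulo $X$. With $N=-e_1\gamma^\tp$ we find $F(v)=\sum_a(v\gamma)_a\,e_a^2$. Here $w=(1,\dots,1)^\tp$, and $w^*=\gamma$ is arbitrary. The endomorphism $F$ vanishes on $S^2\Pi$, in agreement with the proof of Proposition~\ref{prop:g+1}.
\end{example}

\section{Beyond dimension five}\label{sec:beyond}

Proposition~\ref{prop:tetragonal} holds in every dimension $g$, but good data of genus $g\geq4$ depend on only $2g+3$ parameters. This exceeds $\dim\mathcal A_4=10$ and falls short of $\dim\mathcal A_5=15$. Theorem~\ref{thm:main} shows that no other construction can supply a tetragonal or pentagonal curve on a very general abelian fivefold.

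In dimension six, general abelian varieties are no longer Prym varieties. By \cite{ADFIO}, a general principally polarised abelian sixfold is a Prym--Tyurin variety for a curve of genus $46$, and such a curve has gonality at most $24$. Together with Theorem~\ref{thm:orbits}, this places the covering gonality of a very general abelian sixfold between $7$ and $24$. We do not determine it, and we make no claim that Theorem~\ref{thm:orbits} is sharp for any $g\geq6$.

\end{document}
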